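\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\Per}{\mathcal P}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Bott}{\mathcal B}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\vt}{\vartheta}
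\newcommand{\wh}{\tilde h}

\begin{document}

\title[Sharp stability bounds for convex Reeb flows]{Sharp stability bounds for convex Reeb flows\\ and convex hypersurfaces without elliptic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37J46, 37J25, 53D12}
\keywords{Closed orbits, Conley--Zehnder index, convexity, lens spaces, Ekeland's conjecture}

\begin{abstract}
We determine how many Floquet multipliers strict convexity forces onto the unit circle for Reeb flows on lens spaces. We sharpen the criteria of Abreu and Macarini for non-hyperbolicity and ellipticity to an inequality that is attained in every lens space, every non-trivial homotopy class and every possible index. We also prove a global converse, which characterizes the lens spaces on which every strictly convex contact form of class $C^2$ has an elliptic, or a non-hyperbolic, closed orbit. For the sphere we obtain, in every dimension, a strictly convex $C^2$ hypersurface all of whose closed characteristics are hyperbolic. This disproves Ekeland's conjecture on elliptic closed characteristics in class $C^2$. The conjecture remains open for smoother hypersurfaces.
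\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

This paper concerns the linear stability of closed characteristics on convex hypersurfaces of $\R^{2n+2}$, $n\ge1$, with or without a cyclic symmetry. We ask how much stability is enforced by convexity alone.

Let $\Sigma\subset\R^{2n+2}$ be a compact $C^2$ hypersurface with positive definite second fundamental form. A closed characteristic is \emph{elliptic} if the spectrum of its linearized Poincar\'e map lies on the unit circle, and \emph{hyperbolic} if this spectrum misses the unit circle. Ekeland conjectured that $\Sigma$ always has an elliptic closed characteristic \cite[p.~235]{Eke90}. The conjecture is stated for $C^2$ hypersurfaces in \cite{LWZ} and, recently, in \cite[Conjecture 1]{LO}. It was proved by Ekeland \cite{Eke86} under a pinching condition, by Dell'Antonio, D'Onofrio and Ekeland \cite{DDE} when $\Sigma=-\Sigma$, and by Long and Zhu \cite{LZ} when there are finitely many closed characteristics; see \cite{HO,LO} for refinements of the last case. Long \cite{Lon98} showed that if all closed characteristics are hyperbolic then there are infinitely many of them. To our knowledge it was not known whether this can happen.

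Other cyclic symmetries were treated by Arnaud \cite{Ar}, by Liu, Wang and Zhang \cite{LWZ}, and by Abreu and Macarini \cite{AM}. The main theorem of \cite{AM} attaches numbers $k_a$, $h_a$ and $\wh_a$ to each non-trivial homotopy class $a$ of a lens space $L$. For a convex contact form, a closed orbit in the class $a$ has index at least $k_a$. It is non-hyperbolic if its index is below $h_a$, or below $\wh_a$ in the strictly convex case. It is elliptic if its index is $k_a$ and $a$ satisfies a positivity condition. The last two statements were shown in \cite{AM} to be sharp for particular orbits in $L^{2n+1}_p(1,\dots,1)$. Those examples do not decide whether elliptic or non-hyperbolic orbits must exist when the criteria do not apply.

We first replace the two criteria by one inequality between the index and the number of multipliers on the unit circle (Theorem \ref{thm:main}). This follows quickly from the estimates in \cite{AM}. For strictly convex forms the inequality is attained in all cases (Theorem \ref{thm:sharp}). It yields a number $e_L$ such that every strictly convex form on $L$ has a closed orbit with at least $2e_L$ multipliers on the unit circle. Our principal result, Theorem \ref{thm:global}, is the converse: there is a strictly convex $C^2$ form on $L$ for which \emph{no} closed orbit has more. For the sphere $e_L=0$, and we get a counterexample to Ekeland's conjecture.

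The closest earlier construction that we know is due to Gryuntal' \cite{Gr}. He found convex metrics on $S^2$, $C^1$-close to the round one, whose closed geodesics without self-intersections are all hyperbolic. Removing stable orbits one scale at a time, at the price of new orbits of higher period, goes back to Bowen and Franks \cite{BF}. Our perturbation lemma is a Hamiltonian form of Franks' lemma \cite{Fr} along an isotopy, in the spirit of \cite{Go}. Our lemma on long orbits is a quantitative relative of \cite[Proposition 4.2]{BCF}, and its proof uses Krein's monotonicity of eigenvalues \cite{Eke90,LM}. Multipliers on the unit circle were counted under partial symmetries in \cite{DL}. The main difficulty here is to keep the hypersurface strictly convex through infinitely many perturbations, the first of which are not $C^2$-small.

\subsection{Main results}

Let $p\geq1$ and let $\ell_0,\dots,\ell_n$ be integers coprime to $p$. Let $\Z_p$ act on $\C^{n+1}$ with its generator multiplying $z_i$ by $e^{2\pi\ii\ell_i/p}$, and put $L=L_p^{2n+1}(\ell_0,\dots,\ell_n)=S^{2n+1}/\Z_p$. The case $p=1$ is the sphere. A contact form $\alpha$ for the standard contact structure $\xi$ of $L$ corresponds to a $\Z_p$-invariant function $H\colon\C^{n+1}\setminus\{0\}\to(0,\infty)$, homogeneous of degree two. Its Reeb flow is the quotient of the Hamiltonian flow of $H$ on $\Sigma=H^{-1}(1)$. We say that $\alpha$ is of class $C^r$ if $H$ is, that it is \emph{convex} if $\Hess H\geq0$, and that it is \emph{strictly convex} if $\Hess H>0$. The \emph{round form} is given by $H=\pi|z|^2$.

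We identify $\pi_1(L)$ with $\Z_p$, so that an orbit of period $T$ has class $a$ if its lifts satisfy $x(T)=a\cdot x(0)$. A non-trivial $a$ multiplies $z_i$ by $e^{2\pi\ii\ell_i^a/p}$, where $-p/2<\ell_i^a\le p/2$ and $\ell^a_i\ne0$. These are the \emph{homotopy weights} of $a$. The numbers defined in \cite{AM} can be written as
\begin{align*}
k_a&=\#\{i;\,\ell_i^a<0\}-\#\{i;\,\ell_i^a>0\}+\frac2p\sum_i\ell_i^a+1,\\
h_a&=k_a-1+\max_{0\le s<p/2}\big(\#\{i;\,0<\ell_i^a\le s\}-\#\{i;\,-s\le\ell_i^a<0\}\big),\\
\wh_a&=k_a-1+\max_{0<s\le p/2}\big(\#\{i;\,0<\ell_i^a\le s\}-\#\{i;\,-s<\ell_i^a<0\}\big).
\end{align*}
We set
\[
e_L=\max\big(\{0\}\cup\{\wh_a-k_a;\ a\ \text{non-trivial}\}\big)\in\{0,\dots,n\}.
\]
Thus $e_L=n$ exactly when some non-trivial class has only positive homotopy weights.

\begin{example}\label{ex}
The following values come directly from the definition.
\begin{enumerate}
\item For the sphere $e_L=0$. For $L_p^{2n+1}(1,\dots,1)$ with $p\geq2$ we have $e_L=n$.
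\item For $L_p^{2n+1}(1,-1,\dots,1,-1)$ with $n$ odd and $p\geq3$ odd, $e_L=(n-1)/2$.
\item For $L_p^{4m-1}(1,-1,2,-2,\dots,m,-m)$ with $p>2m$ prime, $e_L=0$.
\end{enumerate}
\end{example}

For a symplectic matrix $M$, let $2e(M)$ be the number of its eigenvalues on the unit circle, counted with algebraic multiplicity. For a closed orbit $\ga$, let $e(\ga)$ be this invariant of its linearized Poincar\'e map. So $\ga$ is hyperbolic if $e(\ga)=0$ and elliptic if $e(\ga)=n$. We write $\mu(\ga)$ for the rational valued Conley--Zehnder index of \cite{AM}. On the class $a$ it takes values in $k_a+\Z$.

\begin{theorem}\label{thm:main}
Let $\alpha$ be a convex (resp.\ strictly convex) contact form of class $C^2$ on $L$, and let $\ga$ be a closed orbit in a non-trivial class $a$. Then $\mu(\ga)\ge k_a$ and
\[
e(\ga)\geq h_a-\mu(\ga)\qquad\big(\text{resp.}\ \ e(\ga)\geq \wh_a-\mu(\ga)\big).
\]
\end{theorem}

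The second and third assertions of \cite[Theorem 1.4]{AM} are the cases where the right hand side is positive and where it equals $n$.

\begin{theorem}\label{thm:sharp}
For every $L$, every non-trivial class $a$ and every integer $k\geq0$, there is a smooth strictly convex contact form on $L$ with a simple closed orbit $\ga$ in the class $a$ such that $\mu(\ga)=k_a+k$ and $e(\ga)=\max\{\wh_a-\mu(\ga),0\}$.
\end{theorem}

The next theorem shows that nothing more can be gained by looking at all closed orbits together.

\begin{theorem}\label{thm:global}
The following holds for every $n\geq1$, every $p\geq1$ and all weights.
\begin{enumerate}
\item Every strictly convex contact form of class $C^2$ on $L$ has a closed orbit $\ga$ with $e(\ga)\geq e_L$.
\item Arbitrarily $C^1$-close to the round form there is a strictly convex contact form of class $C^2$ on $L$ such that $e(\ga)\le e_L$ for every closed orbit $\ga$. All but finitely many of its simple closed orbits are hyperbolic.
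\end{enumerate}
\end{theorem}

Taking $p=1$ gives the counterexample.

\begin{corollary}\label{cor:ekeland}
For every $n\geq1$ there is a compact $C^2$ hypersurface in $\R^{2n+2}$, with positive definite second fundamental form, all of whose closed characteristics are hyperbolic. It can be taken arbitrarily $C^1$-close to a round sphere.
\end{corollary}

By Example \ref{ex}, such hypersurfaces in $\R^{4m}$ can also be invariant under a free unitary action of $\Z_p$, for any prime $p>2m$. The extreme values of $e_L$ give the following equivalences.

\begin{corollary}\label{cor:iff}
Consider the strictly convex contact forms of class $C^2$ on $L$.
\begin{enumerate}
\item All of them have an elliptic closed orbit if and only if some non-trivial class has only positive homotopy weights.
\item All of them have a non-hyperbolic closed orbit if and only if $\wh_a>k_a$ for some non-trivial class $a$.
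\end{enumerate}
\end{corollary}

The ``if'' parts are contained in \cite{AM} (see also \cite{LWZ}); the ``only if'' parts are new. With \cite[Corollary 1.10]{AM}, we see that in dimension three the exceptions to Assertion 1 are precisely the spaces $L^3_p(1,-1)$ with $p$ odd.

For smooth forms we can control the orbits up to any given period.

\begin{corollary}\label{cor:smooth}
Let $T>0$. Arbitrarily $C^1$-close to the round form there is a smooth strictly convex contact form on $L$ whose closed orbits of period at most $T$ all satisfy $e(\ga)\le e_L$.
\end{corollary}

Indeed, let smooth forms $\alpha_\nu$ converge in $C^2$ to the form $\alpha$ of Theorem \ref{thm:global}(2). Closed orbits of $\alpha_\nu$ of period at most $T$ subconverge, together with their linearized flows, to a closed orbit of $\alpha$. Since $e$ is upper semicontinuous, $\alpha_\nu$ has the required property for large $\nu$.

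\begin{remark}
We do not know whether Theorem \ref{thm:global}(2), or Corollary \ref{cor:ekeland}, holds in class $C^3$ or $C^\infty$. The supports of our perturbations shrink too fast to control third derivatives. Corollary \ref{cor:smooth} shows that a proof of the smooth conjecture could not give a bound for the period of the elliptic orbit that is uniform on a $C^1$-neighborhood of the round sphere.
\end{remark}

\subsection{Organization of the paper}
Section \ref{sec:tools} recalls the index estimates of \cite{AM} and develops our tools. Theorem \ref{thm:main} is proved in Section \ref{sec:main} and Theorem \ref{thm:global} in Section \ref{sec:global}. The proof of Theorem \ref{thm:sharp} comes last, in Section \ref{sec:sharp}, because it uses a lemma from Section \ref{sec:global}.

\subsection{Conventions}
We identify $\R^{2m}$ with $\C^m$, denote by $J$ the multiplication by $\ii$, and write Hamilton's equation as $\dot z=J\nabla H$. A short positive rotation of the plane has index $1$, and the index is extended to degenerate paths by lower semicontinuity. Inequalities between symmetric matrices are those of quadratic forms, and a number $c$ also stands for $c\,\Id$. For time dependent Hamiltonians, $\nabla$ and $\Hess$ refer to the space variable.

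\section{Index theory and periodic Hamiltonians}\label{sec:tools}

\subsection{Bott's function}

Let $\ga$ be a closed orbit of period $T$ in a non-trivial class $a$. Let $\Ga(t)$, $0\le t\le T$, be the linearized flow of $H$ along a lift of $\ga$, and let $\Theta_a$ act on the $i$-th complex line as $2\pi\ell_i^a/p$. The index formula \cite[Proposition 2.4]{AM} reads
\begin{equation}\label{eq:index}
\mu(\ga)=\mu\big(t\mapsto e^{-tJ\Theta_a/T}\Ga(t)\big)+1+\frac2p\sum_i\ell_i^a .
\end{equation}
(In \cite{AM} the last term appears as the contribution of a correcting loop.) Let $\Bott_\ga\colon S^1\to k_a+\Z$ be Bott's function of the linearized Reeb flow along $\ga$, shifted by a constant so that $\Bott_\ga(1)=\mu(\ga)$. We use the following results.

\begin{theorem}[\cite{AM}]\label{thm:AM}
Let $\alpha$ be convex (resp.\ strictly convex) and let $a$ be non-trivial.
\begin{enumerate}
\item Every closed orbit $\ga$ in the class $a$ satisfies $\mu(\ga)\geq k_a$ and $\max\Bott_\ga\geq h_a$ (resp.\ $\max\Bott_\ga\geq\wh_a$).
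\item If $\alpha$ is smooth, some closed orbit in the class $a$ has index $k_a$.
\end{enumerate}
\end{theorem}

These are statements (A) and (B) of \cite[Section 3]{AM}, and \cite[Theorem 1.6(1)]{AM}. The proof of the first compares the path in \eqref{eq:index} with a path of rotations. It uses only the continuous path $\Hess H$ along the orbit, so it holds in class $C^2$.

Let $P$ be the linearized Poincar\'e map and let $\eta_z$ be the algebraic multiplicity of $z$ as an eigenvalue of $P$. By \cite[Chapter 9]{Lon02}, $\Bott_\ga(\bar z)=\Bott_\ga(z)$ and
\begin{equation}\label{eq:splitting}
\Bott_\ga(e^{\ii\theta})=\Bott_\ga(1)+S^+_1+\sum_{0<\phi<\theta}\big(S^+_{e^{\ii\phi}}-S^-_{e^{\ii\phi}}\big)-S^-_{e^{\ii\theta}},\qquad 0<\theta\le\pi,
\end{equation}
where the splitting numbers of $P$ satisfy $S_z^\pm\geq0$, $S_z^+=S^-_{\bar z}$ and $S_z^++S_z^-\le\eta_z$.

\subsection{Loops of symmetric matrices}

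For $q\in\N$, let $\A_q$ be the space of smooth $q$-periodic maps from $\R$ to the symmetric $2n\times2n$ matrices, with the uniform norm. We call its elements \emph{loops}, and $A>B$ means $A(t)>B(t)$ for all $t$. Let $\Ga_A$ be the fundamental solution of $\dot y=JAy$. We write $M(A)=\Ga_A(q)$ for the monodromy, $\mu(A)$ for the index of $\Ga_A|_{[0,q]}$, and $e(A)=e(M(A))$. A loop is \emph{non-degenerate} if $1$ is not an eigenvalue of $M(A)$, and \emph{hyperbolic} if $e(A)=0$. The number $e(A)$ does not change if $A$ is shifted in time or regarded as an element of $\A_{mq}$.

We need four elementary facts.
\begin{itemize}
\item[(L1)] The function $e$ is upper semicontinuous, and $\mu$ is locally constant on non-degenerate loops.
\item[(L2)] If $D>0$, then $\mu(A+sD)$ is non-decreasing in $s$ and tends to infinity. The degenerate values of $s$ are isolated, and at each of them the index jumps by $\dim\ker(M(A+sD)-\Id)$. This holds because all crossing forms are positive definite \cite{Lon02,RS}.
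\item[(L3)] Let $\chi\geq0$ be a smooth function supported in $(0,q)$ with integral one. For a symmetric matrix $S$, define $A^S\in\A_q$ on $[0,q]$ by $A^S=A+\chi\,\Ga_A^{-T}S\,\Ga_A^{-1}$. Differentiation shows that $\Ga_{A^S}(t)=\Ga_A(t)\exp\big(\int_0^t\chi\cdot JS\big)$. Hence $M(A^S)=M(A)e^{JS}$. In particular $M\colon\A_q\to\Sp(2n)$ is open and has surjective derivative.
\item[(L4)] If $M(A)$ preserves an isotropic subspace $F$, then $A$ is a limit of loops with $e\le n-\dim F$. To see this, compose $M(A)$ with the symplectic map that is $1+\ep$ on $F$, $(1+\ep)^{-1}$ on $JF$ and the identity on $(F+JF)^\perp$. For small $\ep>0$ the eigenvalues on $F$, and their inverses, are off the unit circle. Now use (L3).
\end{itemize}

The next lemma lets us deform a loop while keeping it above a given one.

\begin{lemma}\label{lem:connected}
Let $B\in\A_q$ be non-degenerate and let $k\geq\mu(B)$ be an integer. Let $\Nn(B,k)$ be the set of non-degenerate loops $A>B$ with $\mu(A)=k$.
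\begin{enumerate}
\item $\Nn(B,k)$ is non-empty, and any two of its elements are joined by a smooth path in it.
\item $\Nn(B,k)$ contains a loop $A$ with $e(A)\le e(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take loops $D_0,D_1>0$ and put $D_u=(1-u)D_0+uD_1$. Consider the loops
\[
A(u,s,X)=B+s(D_u+X),\qquad u\in[0,1],\quad s\in[s_0,s_1],\quad X\in\A_q\ \text{small}.
\]
By (L1) and (L2) we can choose $0<s_0<1<s_1$ so that, for all $u$ and all small $X$, the loop $A(u,s_0,X)$ is non-degenerate of index $\mu(B)$ and $A(u,s_1,X)$ has index greater than $k$. By (L3) and compactness, there is a finite dimensional subspace of $\A_q$ on which $X\mapsto M(A(u,s,X))$ is a submersion near $0$ for all $(u,s)$.

The matrices $M\in\Sp(2n)$ with $\dim\ker(M-\Id)=j$ form a submanifold of codimension $j(j+1)/2$ \cite{RS}. This is at least $3$ for $j\geq2$. By parametric transversality, there are arbitrarily small $X$ for which the two-parameter family $M(A(u,s,X))$ misses all these submanifolds with $j\geq2$. Fix such an $X$. By (L2), for each $u$ the index of $A(u,s,X)$ grows with $s$ by unit jumps. Therefore
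\[
I_u=\{s\in[s_0,s_1];\ A(u,s,X)\in\Nn(B,k)\}
\]
is a non-empty interval. In particular $\Nn(B,k)$ is non-empty.

Suppose that $B+D_0$ and $B+D_1$ lie in the open set $\Nn(B,k)$. For small $X$ they are joined in it to $A(0,1,X)$ and $A(1,1,X)$ by segments. The set $\{(u,s);\,s\in I_u\}$ is open in the rectangle and has non-empty convex slices. A partition of unity therefore gives a smooth function $s(u)\in I_u$ with $s(0)=s(1)=1$. Concatenate the path $A(u,s(u),X)$ with the two segments, and reparametrize to make the result smooth.

(2) If $e(B)=n$, any element will do. Otherwise $M=M(B)$ has a non-zero unstable space. Choose a basis of this space in which the restriction $Q$ of $M$ satisfies $\|Q^{-1}\|<1$, and take the dual basis of the stable space. Then $M=M_c\oplus Q\oplus Q^{-T}$, where $M_c$ has its spectrum on the unit circle.

Put $m=k-\mu(B)$. Let $S\geq0$ be such that $e^{\tau JS}$ rotates by the angle $m\pi\tau$ the plane spanned by the first basis vector and its dual, and fixes the symplectic complement of this plane. With $\sigma=\diag((-1)^m,1,\dots,1)$ we have
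\[
M(B^S)=M_c\oplus Q\sigma\oplus(Q\sigma)^{-T},\qquad\|(Q\sigma)^{-1}\|<1.
\]
So $B^S$ is non-degenerate, $B^S\geq B$ and $e(B^S)=e(B)$.

By (L3), $\mu(B^S)-\mu(B)$ is the crossing number of the path $\tau\mapsto Me^{\tau JS}$, $0\le\tau\le1$, with $\{\det(\,\cdot-\Id)=0\}$. Deform $Q$ to $\diag(\pm2,2,\dots,2)$ keeping $\|Q^{-1}\|<1$. The endpoints of the path stay non-degenerate, so this number does not change. The path now moves only in one plane, where it is a positive path with trace $\pm\frac52\cos(m\pi\tau)$. It has exactly $m$ crossings, all simple. Hence $\mu(B^S)=k$, and by (L1) we can take $A=B^S+\ep$ with $\ep>0$ small.
\end{proof}

\subsection{From periodic Hamiltonians to contact forms}\label{sec:tube}

Consider the ellipsoid $H_0=1$, where $H_0=\sum_j\pi|z_j|^2/r_j$. Its intersections with the coordinate lines are called its \emph{axes}. Fix one axis, and renumber the coordinates so that it lies in the $z_0$-line. Let $g$ be the generator of $\Z_p$ that multiplies $z_0$ by $e^{2\pi\ii/p}$. It multiplies $z_j$ by $e^{\ii\theta_j}$ for some $\theta_j\in\frac{2\pi}p\Z$, $j=1,\dots,n$. Let $\Theta$ be the symmetric matrix on $\C^n$ that acts as $\theta_j$ on the $j$-th line. For $b\in\R^n$, let $\Delta(b)$ act on that line as $b_j-\theta_j$. Put
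\[
K_0(v)=\tfrac12\langle\Delta(b^0)v,v\rangle,\qquad b^0_j=\frac{2\pi r_0}{p\,r_j},\qquad v\in\C^n.
\]

We consider Hamiltonians $K\colon\R/\Z\times\C^n\to\R$ of class $C^2$ that equal $K_0$ for $|v|\geq1$. The closed unit ball is invariant under their flows. Periods of solutions of $\dot x=J\nabla K(t,x)$ are always understood to be positive integers. The \emph{Hessian loop} of a $q$-periodic solution $x$ is $A[x](t)=\Hess K(t,x(t))$. Its monodromy is the derivative of the time-$q$ map at $x(0)$. (If $K$ is only $C^2$, the loop is only continuous, which does not affect the definitions of $M$, $\mu$ and $e$.) The \emph{graph} of $x$ is $\{(t\bmod1,x(t))\}$. It is an embedded circle, and two solutions have disjoint graphs unless they differ by an integer shift of time.

\begin{lemma}\label{lem:tube}
Suppose that $\Hess K>-\Theta$ everywhere. For small $\delta>0$, the ellipsoid can be modified inside the tube $\{|(z_1,\dots,z_n)|\le\delta\}$ to a $\Z_p$-invariant hypersurface with the following properties.
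\begin{enumerate}
\item It defines a strictly convex contact form on $L$, of class $C^2$, and smooth if $K$ is smooth. The modification tends to zero in $C^1$ as $\delta\to0$.
\item The tube is invariant under the flow. The closed orbits $\ga$ in its quotient that wind $q$ times around it correspond to the $q$-periodic solutions $x$ of $K$ in the unit ball, up to shifts. Such an orbit has class $g^q$, is simple if and only if $q$ is the minimal period of $x$, and satisfies $e(\ga)=e(A[x])$.
\item When $g^q$ is non-trivial, $\mu(\ga)-\mu(A[x])$ depends only on $q$, the axis, $\Theta$ and $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $z_0=|z_0|e^{2\pi\ii t/p}$ and $w=(z_1,\dots,z_n)=e^{tJ\Theta}v$. In these coordinates $g$ acts by $t\mapsto t+1$. Let $V=K-K_0$. On a fixed thin neighborhood of the ellipsoid define the $\Z_p$-invariant function
\[
G=H_0+\frac p{r_0}\,\delta^2\,V(t,v/\delta).
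\]
The added term vanishes for $|w|\geq\delta$, and $|z_0|$ is bounded away from zero on its support. As a function of $(t,w)$, its first derivatives are $O(\delta)$, and so are its second derivatives involving $t$. Hence, in the tube,
\[
\Hess G=\frac{2\pi}{r_0}\Id_{\C}\ \oplus\ \frac p{r_0}\,e^{tJ\Theta}\big(\Hess K(t,v/\delta)+\Theta\big)e^{-tJ\Theta}+O(\delta),
\]
which is positive definite for small $\delta$. So $\Sigma=G^{-1}(1)$ is $C^1$-close to the ellipsoid, is starshaped, and has positive definite second fundamental form. Let $H$ be the associated homogeneous function. At $z\in\Sigma$, its Hessian is positive on $T_z\Sigma$, and Euler's identity gives $\Hess H(z,\cdot)=dH$ and $\Hess H(z,z)=2$. Thus $\Hess H>0$, which proves (1).

In the tube, $\Sigma/\Z_p$ is a graph over $\{(t,v)\in\R/\Z\times\C^n;\,|v|\le\delta\}$. The flow of $\frac{r_0}pG$ satisfies $\dot t=1$ and $\dot x=J\nabla K(t,x)$, where $x=v/\delta$. This gives (2).

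Projection along the flow to the slices $\{t=\mathrm{const}\}$ trivializes $\xi$ over the tube, and the index of $\ga$ in this trivialization is $\mu(A[x])$. The homotopy class of the trivialization does not depend on $K$, $\delta$ or the $r_j$, since it varies continuously with them. A change of trivialization over the tube shifts the index by an amount that depends only on the winding number. This gives (3).
\end{proof}

\subsection{Changing the Hessian loop of a periodic solution}

\begin{lemma}\label{lem:cutoff}
Let $K$ be smooth and let $x$ be a periodic solution of minimal period $q$. Let $A_u$, $0\le u\le1$, be a smooth path in $\A_q$ with $A_0=A[x]$, and put $m=\max_u\|A_u-A_0\|$. There are smooth Hamiltonians $K_\nu$, for large $\nu\in\N$, with the following properties as $\nu\to\infty$.
\begin{enumerate}
\item $K_\nu-K$ is supported in the $e^{-\nu}$-neighborhood of the graph of $x$ and tends to zero in $C^1$. The curve $x$ is a solution of $K_\nu$ with Hessian loop $A_1$.
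\item On that neighborhood, $\Hess K_\nu$ is uniformly $o(1)$-close to the compact set $\{A_u(t)\}$. Moreover $\|\Hess(K_\nu-K)\|\le m+o(1)$, and all second derivatives of $K_\nu-K$ in $(t,v)$ are bounded by $(1+\max|\dot x|)^2m+o(1)$.
\item If $x_\nu$ is a solution of $K_\nu$ and $x_\nu(0)\to x(0)$, then along a subsequence $\Hess K_\nu(t,x_\nu(t))$ converges locally uniformly to $A_u(t)$, for some $u\in[0,1]$.
\item If in addition every $x_\nu$ is $q$-periodic and every $A_u$ is non-degenerate, then $x_\nu=x$ for large $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Reparametrize the path to be constant near its ends, and extend it to all $u\in\R$ by constants. Near the graph of $x$ use the coordinates $t\in\R/q\Z$ and $y=v-x(t)$. Put $S_u=A_u-A_0$ and
\[
K_\nu=K+V_\nu,\qquad V_\nu(t,y)=\tfrac12\big\langle S_{u_\nu(y)}(t)\,y,\,y\big\rangle,\qquad u_\nu(y)=-1-\frac{\log|y|}\nu .
\]
Then $V_\nu=0$ for $|y|\geq e^{-\nu}$, and $V_\nu=\frac12\langle S_1y,y\rangle$ for $|y|\le e^{-2\nu}$. The first two derivatives of $u_\nu$ have norms $1/(\nu|y|)$ and $1/(\nu|y|^2)$. Therefore
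\begin{gather*}
\nabla V_\nu=S_{u_\nu(y)}\,y+O(|y|/\nu),\qquad\Hess V_\nu=S_{u_\nu(y)}+O(1/\nu),\\
\partial_tV_\nu=O(|y|^2),\qquad\partial_t^2V_\nu=O(|y|^2),\qquad\partial_t\nabla V_\nu=O(|y|),
\end{gather*}
with constants independent of $\nu$. In particular
\begin{equation}\label{eq:hess}
\Hess K_\nu(t,x(t)+y)=A_{u_\nu(y)}(t)+O(|y|)+O(1/\nu).
\end{equation}
The time derivative at fixed $v$ is $\partial_t-\dot x\cdot\nabla$. So (1) and (2) follow.

Let $y_\nu=x_\nu-x$. Assertion (3) is clear if $y_\nu=0$ for infinitely many $\nu$, so assume that $y_\nu\neq0$ for all $\nu$. We have
\begin{equation}\label{eq:ode}
\dot y_\nu=JA_{u_\nu(y_\nu)}(t)\,y_\nu+O(|y_\nu|^2)+O(|y_\nu|/\nu).
\end{equation}
Thus $|\dot y_\nu|\le C|y_\nu|$ with $C$ independent of $\nu$. On a compact time interval $y_\nu\to0$ and $\log|y_\nu|$ has bounded oscillation, so the oscillation of $u_\nu(y_\nu)$ tends to zero. Along a subsequence, $A_{u_\nu(y_\nu)}$ therefore converges to $A_u$ for some $u\in[0,1]$. With \eqref{eq:hess} this gives (3). By \eqref{eq:ode}, a further subsequence of $y_\nu/|y_\nu(0)|$ converges to a non-zero solution of $\dot y=JA_uy$. If the $x_\nu$ are $q$-periodic, so is this solution, and $A_u$ is degenerate. This proves (4).
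\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

By \eqref{eq:splitting} and the properties of the splitting numbers, for $0<\theta\le\pi$ we have
\[
\Bott_\ga(e^{\ii\theta})-\mu(\ga)\le S_1^++\sum_{0<\phi<\pi}S^+_{e^{\ii\phi}}\le\frac{\eta_1}2+\sum_{0<\phi<\pi}\eta_{e^{\ii\phi}}\le e(\ga).
\]
Hence $\max\Bott_\ga\le\mu(\ga)+e(\ga)$, and the theorem follows from Theorem \ref{thm:AM}(1). \qed

\section{Proof of Theorem \ref{thm:global}}\label{sec:global}

\subsection{Proof of Assertion 1}

If $e_L=0$, we only need the classical existence of a closed characteristic on a convex hypersurface \cite{Eke90}. Otherwise choose $a$ with $\wh_a-k_a=e_L$. Approximate $H$ in $C^2$ on the unit sphere by smooth invariant homogeneous functions $H_\nu$ with $\Hess H_\nu\geq c_0>0$. By Theorems \ref{thm:AM}(2) and \ref{thm:main}, $H_\nu$ has a closed orbit $\ga_\nu$ in the class $a$ with $\mu(\ga_\nu)=k_a$ and $e(\ga_\nu)\geq e_L$.

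Let $T_\nu$ be its period. The path in \eqref{eq:index} is generated by symmetric matrices bounded below by $c_0-\pi/T_\nu$. By monotonicity of the index, its index is at least that of the rotation of $\C^{n+1}$ by the angle $c_0T_\nu-\pi$. So the periods $T_\nu$ are bounded. A subsequence of $\ga_\nu$ converges to a closed orbit $\ga$ of $H$ in the class $a$, and $e(\ga)\geq e_L$ by upper semicontinuity. \qed

\subsection{Idea of the proof of Assertion 2}

Start with an almost round irrational ellipsoid. Its only closed orbits are the axes. By Lemma \ref{lem:tube} we may work near each axis with a periodic Hamiltonian $K$, for which convexity means $\Hess K>-\Theta$.

Suppose that the Hessian loop of an orbit of period $q$ can be deformed, through non-degenerate loops, to one with $e\le e_L$. Lemma \ref{lem:cutoff} realizes the deformation without creating orbits of period less than $2q$. We can therefore treat the periods in $[1,2)$, $[2,4)$, $[4,8)$, and so on, in turn.

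For a long orbit the deformation has size $O(1/q)$, which is summable over these blocks. For short orbits it is large, and we need a margin of convexity that does not depend on the number of steps. We get it by keeping each loop above a \emph{barrier}, that is, a loop $B>-\Theta+c$ with $e(B)\le e_L$. The Hessian loops of newly created orbits are close to iterates of loops in the deformation, so they inherit the barrier.

\subsection{Proof of Assertion 2}

Fix an axis and use the notation of Section \ref{sec:tube}. Fix an irrational multiple $\rho$ of $\pi$ with
\[
\frac{2\pi}{p+1}<\rho<\frac{2\pi}p .
\]
The constant loop $B_\rho=\rho-\Theta$ is non-degenerate in every $\A_q$. For $0<c<\rho$ define
\[
\U_q=\{A\in\A_q;\ A>B_\rho\}\ \cup\ \{A\in\A_q;\ A>B\text{ for some }B\in\A_q\text{ with }B>-\Theta+c,\ e(B)\le e_L\}.
\]
The set $\U_q$ is open and invariant under time shifts. It is contained in $\U_{mq}$ for every $m\in\N$, and its elements satisfy $A>-\Theta+c$. The next two lemmas are proved in Sections \ref{sec:short} and \ref{sec:long}.

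\begin{lemma}\label{lem:short}
There is $c\in(0,\rho)$ with the following property. For every $q$, each non-degenerate $A\in\U_q$ is joined by a smooth path of non-degenerate loops in $\U_q$ to a loop $A'$ with $e(A')\le e_L$.
\end{lemma}

\begin{lemma}\label{lem:long}
Each non-degenerate $A\in\A_q$ is joined to a hyperbolic loop by a smooth path of non-degenerate loops $A_u$ with $\|A_u-A\|<4n/q$.
\end{lemma}

The symplectic matrices with no root of unity as an eigenvalue are dense, by Baire's theorem. By (L1) and (L3), we may assume in both lemmas that the final loop has such a monodromy.

Fix $c$ as in Lemma \ref{lem:short}, and a power of two $N_*\geq20n/c$. Choose $r_0,\dots,r_n$ with pairwise irrational ratios and so close to $1$ that $2\pi r_i/(pr_j)>\rho$ for all $i,j$. Then $\Hess K_0>B_\rho$, and the only periodic solution of $K_0$ is the origin.

We work with smooth Hamiltonians $K$ such that $K-K_0$ has compact support in $\R/\Z\times\{|v|<1\}$. All their periodic solutions lie in the open unit ball. Let $\Per_N(K)$ be the set of periodic solutions of minimal period less than $N$. For a power of two $N$, we call $K$ \emph{$N$-good} if the following holds.
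\begin{itemize}
\item[(G1)] $\Per_N(K)$ is finite. For $x\in\Per_N(K)$, no eigenvalue of $M(A[x])$ is a root of unity, and $e(A[x])\le e_L$. If the minimal period of $x$ is at least $N_*$, then $e(A[x])=0$.
\item[(G2)] If $N\le N_*$, then $\Hess K>-\Theta+c$ everywhere, and $A[x]\in\U_q$ for every $q<N_*$ and every $q$-periodic solution $x$.
\end{itemize}
The Hamiltonian $K_0$ is $1$-good. Condition (G2) is $C^2$-open, because $\U_q$ is open and $q$-periodic solutions of nearby Hamiltonians subconverge to $q$-periodic solutions of $K$.

\begin{lemma}\label{lem:step}
Let $K$ be $N$-good. Arbitrarily $C^1$-close to $K$ there is a $2N$-good $K'$ such that $\Per_N(K')=\Per_N(K)$ and $K'=K$ near the graphs of these solutions. If $N\geq N_*$, then also
\[
\|\Hess(K'-K)\|\le\frac{5n}N,\qquad\|K'-K\|_{C^2}\le\frac CN,
\]
where $C$ depends only on $n$ and on a bound for $|\nabla K|$ on the unit ball.
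\end{lemma}

\begin{proof}
Call the elements of $\Per_N(K)$ \emph{old}.

\emph{Step 1: non-degeneracy.} For $N\le q<2N$, let $Y_q$ be the set of initial points of the $q$-periodic solutions that are not old. By (G1), old solutions are non-degenerate for all their periods, hence isolated. So $Y_q$ is compact. A solution starting in $Y_q$ has minimal period $q$, because proper divisors of $q$ are less than $N$. It passes once per period through each point of its graph. Hence Hamiltonians supported near one such point move its endpoint, to first order, in any prescribed direction.

By compactness there is a finite dimensional space of Hamiltonians $W$, supported in the open unit ball and away from the old graphs, such that $(v,W)\mapsto\varphi^q_{K+W}(v)-v$ is a submersion along $Y_q\times\{0\}$ for each of these $q$. Here $\varphi^q$ denotes the time-$q$ map. By Sard's theorem there are arbitrarily small $W$ for which all $q$-periodic solutions of $K+W$ with $q<2N$ are non-degenerate, and so finite in number. For small $W$, the set $\Per_N$ and condition (G2) are preserved. We replace $K$ by $K+W$.

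\emph{Step 2: the perturbation.} Call a solution \emph{new} if its minimal period $q$ lies in $[N,2N)$. Choose one new solution $x$ in each class modulo shifts. Take a path of non-degenerate loops starting at $A[x]$. If $N<N_*$, use Lemma \ref{lem:short}, which applies by (G2) since $q<2N\le N_*$. If $N\geq N_*$, use Lemma \ref{lem:long}. Apply Lemma \ref{lem:cutoff} to all these solutions at once. For large $\nu$ the supports are disjoint from each other and from the old graphs. We claim that the resulting $K_\nu$ can be taken as $K'$. The estimates follow from parts (1) and (2) of Lemma \ref{lem:cutoff}. So does the inequality $\Hess K_\nu>-\Theta+c$ when $N<N_*$.

\emph{Step 3: periodic solutions of $K_\nu$.} Fix $q$, and let $x_\nu$ be $q$-periodic solutions of $K_\nu$ for a sequence $\nu\to\infty$. Since $K_\nu\to K$ in $C^1$, a subsequence converges uniformly to a $q$-periodic solution $x$ of $K$. There are two cases.

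If $x$ is not new, then $K_\nu=K$ on a fixed neighborhood of its graph for large $\nu$. Hence $A[x_\nu]\to A[x]$. If $q<2N$, then $x$ is non-degenerate and $x_\nu=x$ for large $\nu$.

If $x$ is new, we may shift time so that it is a chosen representative. Its minimal period $q_0$ divides $q$. By Lemma \ref{lem:cutoff}(3), a subsequence of $A[x_\nu]$ converges to a loop $A_u$ of the chosen path. When $N<N_*$, this loop lies in $\U_{q_0}\subset\U_q$. If $q<2N$, then $q=q_0$, and $x_\nu=x$ for large $\nu$ by Lemma \ref{lem:cutoff}(4).

Apply this to the finitely many $q<2N$. We get $\Per_{2N}(K_\nu)=\Per_{2N}(K)$ for large $\nu$, and (G1) follows from the choice of the paths. If $N<N_*$, apply it also to the finitely many $q<N_*$. In both cases the limit loop lies in the open set $\U_q$, so (G2) holds for large $\nu$.
\end{proof}

Starting from $K^0=K_0$, Lemma \ref{lem:step} gives $2^k$-good Hamiltonians $K^k$. We choose the $C^1$-sizes of the steps as follows. For $q<2^k$, let $Z_q$ be the set of fixed points of $\varphi^q_{K^k}$. It is finite and independent of $k$. The map $\varphi^q_{K^k}$ has no fixed point in the compact set
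\[
X_{k,q}=\{v;\ |v|\le1,\ \operatorname{dist}(v,Z_q)\geq1/k\}.
\]
By Gronwall's inequality there is $\ep_k\in(0,1)$ such that the same is true, for all $q<2^k$, for every $C^2$ Hamiltonian within $C^1$-distance $\ep_k$ of $K^k$. For each $k\geq1$ we require that the $C^1$-sizes of all steps after $K^k$ add up to less than $\ep_k$.

Then $|\nabla K^k|$ is uniformly bounded on the unit ball. So the $C^2$-estimate in Lemma \ref{lem:step} is summable, and $K^k$ converges in $C^2$ to a Hamiltonian $K$ that equals $K_0$ for $|v|\geq1$. By (G2) for $N=N_*$ and the Hessian estimate,
\[
\Hess K\geq-\Theta+c-\frac{10n}{N_*}\geq-\Theta+\frac c2 .
\]
Every point of the unit ball outside $Z_q$ lies in $X_{k,q}$ for large $k$, so it is not fixed by $\varphi^q_K$. Each $x\in\Per_{2^k}(K^k)$ is a solution of all later Hamiltonians with the same Hessian loop, and therefore also of $K$. We conclude that all periodic solutions of $K$ satisfy $e(A[x])\le e_L$. Those of minimal period at least $N_*$ are hyperbolic, and the others are finite in number.

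Carry out this construction for each of the $n+1$ axes, and apply Lemma \ref{lem:tube} in disjoint tubes. Outside the tubes the flow is that of the ellipsoid. It has no closed orbits there, because the ratios $r_i/r_j$ are irrational. The resulting form is strictly convex, of class $C^2$, and has the stated closed orbits. It is as $C^1$-close to the round form as we wish when the $r_j$ are close to $1$ and $\delta$ is small. \qed

\subsection{Proof of Lemma \ref{lem:short}}\label{sec:short}

We begin with the combinatorial fact through which $\wh_a$ enters. Suppose that $a=g^q$ is non-trivial, and put $\vt_j=2\pi\ell^a_j/p\in(-\pi,\pi]$ for $j=0,\dots,n$. The monodromy of $\Delta(b)\in\A_q$ rotates the $j$-th line by the angle $qb_j-\vt_j$. Let $I_+=\{j\geq1;\,\vt_j\geq\vt_0\}$ if $\vt_0>0$, and $I_+=\emptyset$ otherwise. For $j\geq1$ put
\[
\beta_j=\vt_j\quad\text{if }j\in I_+,\qquad\beta_j=\vt_j+2\pi\quad\text{if }j\notin I_+ .
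\]

\begin{lemma}\label{lem:matching}
There are $b\in\R^n$ with $0<qb_j<\beta_j$ for all $j$, and a set $U\subset I_+$ with $\#U\le\max\{\wh_a-k_a,0\}$, such that the monodromy of $\Delta(b)\in\A_q$ preserves a Lagrangian subspace of the sum of the lines with $j\notin U$.
\end{lemma}

\begin{proof}
Go through $I_+$ in order of increasing $\vt_j$. Match $j$ with an index $l$, not used before, such that $-\vt_j<\vt_l<0$, whenever there is one. Let $U$ be the set of unmatched elements of $I_+$. If $j$ is the last element of $U$, then all $l$ with $-\vt_j<\vt_l<0$ were matched with earlier elements of $I_+$. Hence
\[
\#U\le\#\{i\in I_+;\,\vt_i\le\vt_j\}-\#\{l;\,-\vt_j<\vt_l<0\}.
\]
The index $0$ satisfies $0<\vt_0\le\vt_j$ and is not in $I_+$. By the definition of $\wh_a$, the right hand side is therefore at most $\wh_a-k_a$.

For a matched pair $(j,l)$, put $qb_j=qb_l=(\vt_j+\vt_l)/2$. The two lines are then rotated by opposite angles, which preserves the Lagrangian plane $\{(\zeta,\bar\zeta);\,\zeta\in\C\}$. For $j\in U$, put $qb_j=\vt_j/2$. For all remaining $j$, put $qb_j=\vt_j+\pi$. The monodromy on such a line is $-\Id$ and preserves the real axis. In each case $0<qb_j<\beta_j$.
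\end{proof}

Next we construct, for each $q$, a barrier $B_q\in\A_q$ with $e(B_q)\le e_L$ and the following property:
\begin{itemize}
\item[$(*)$] for every non-degenerate $A\in\A_q$ with $A>B_\rho$, there is a non-degenerate $A''$ with $\mu(A'')=\mu(A)$, $A''>B_\rho$ and $A''>B_q$.
\end{itemize}

\emph{Case 1: $2q>p$.} Choose $b_j\in[\rho-\pi/q,\rho)$ with $q(b_j-\theta_j)\in\pi\Z$. Then $b_j\geq\rho-2\pi/(p+1)>0$. The monodromy of $\Delta(b)$ is $\pm\Id$ on each line. By (L4) there is a hyperbolic $B_q$ arbitrarily close to $\Delta(b)$, and we take it so close that $B_q<B_\rho$. Then $(*)$ holds with $A''=A$.

\emph{Case 2: $2q\le p$.} Here $a=g^q$ is non-trivial and $\vt_0=2\pi q/p\in(0,\pi]$. By the choice of $\rho$,
\[
\vt_0-\frac{2\pi}p<q\rho<\vt_0 .
\]
All $\vt_j$ are multiples of $2\pi/p$. It follows that $\beta_j$ is the smallest number greater than $q\rho$ that is congruent to $\vt_j$ modulo $2\pi$. Take $b$ from Lemma \ref{lem:matching}, and choose $b'$ with $\max\{b_j,\rho\}<b_j'<\beta_j/q$ for all $j$. The segment from $B_\rho$ to $\Delta(b')$ consists of non-degenerate loops, so $\mu(\Delta(b'))=\mu(B_\rho)$. By (L4) there is $B_q$ arbitrarily close to $\Delta(b)$ with $e(B_q)\le\#U\le e_L$. We take it so close that $B_q<\Delta(b')$. If $A>B_\rho$, then $\mu(A)\geq\mu(\Delta(b'))$ by (L2). Any element $A''$ of $\Nn(\Delta(b'),\mu(A))$ then satisfies $(*)$, and this set is non-empty by Lemma \ref{lem:connected}.

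Choose $c>0$ smaller than $\rho-2\pi/(p+1)$ and than the finitely many numbers $b_j$ of Case 2. Taking each $B_q$ close enough to its $\Delta(b)$, we have $B_q>-\Theta+c$ for all $q$.

Now let $A\in\U_q$ be non-degenerate. Suppose first that $A>B$, where $B>-\Theta+c$ and $e(B)\le e_L$. Replacing $B$ by $B+\ep$ for a small $\ep>0$, we may assume by (L1) and (L2) that $B$ is non-degenerate. Then $\mu(A)\geq\mu(B)$, and Lemma \ref{lem:connected} joins $A$ inside $\Nn(B,\mu(A))\subset\U_q$ to a loop with $e\le e(B)\le e_L$. Suppose next that $A>B_\rho$. Lemma \ref{lem:connected}(1) joins $A$ inside $\Nn(B_\rho,\mu(A))\subset\U_q$ to the loop $A''$ of $(*)$. Since $A''>B_q$, the first case applies to it. \qed

\subsection{Proof of Lemma \ref{lem:long}}\label{sec:long}

We prove the following claim. \emph{Suppose that $A\in\A_q$ is non-degenerate and that $M(A)$ preserves an isotropic subspace $F$ with $\dim F<n$. Then a segment of non-degenerate loops, of length at most $\pi/q$, joins $A$ to a loop whose monodromy preserves a strictly larger isotropic subspace.}

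The lemma follows. Start with $F=0$ and apply the claim at most $n$ times. We reach a non-degenerate loop, within distance $n\pi/q<4n/q$ of $A$, whose monodromy preserves a Lagrangian subspace. By (L4), an arbitrarily short further segment ends at a hyperbolic loop.

To prove the claim, put $F(t)=\Ga_A(t)F$, which is $q$-periodic in $t$. Let $\Pi(t)$ be the orthogonal projection onto $W(t)=(F(t)+JF(t))^\perp$. The symplectic complement of $F(t)$ is $F(t)^\omega=F(t)\oplus W(t)$. Consider the loops
\[
A_s=A+s\Pi,\qquad s\in\R.
\]
Since $\Pi(t)$ vanishes on $F(t)$, the solutions lying in $F(t)$ do not depend on $s$. So $\Ga_{A_s}(t)$ maps $F^\omega$ to $F(t)^\omega$, and $M(A_s)$ induces a symplectic map $P_s$ of $F^\omega/F$. The spectrum of $M(A_s)$ consists of the eigenvalues of $M(A)|_F$, their inverses, and the eigenvalues of $P_s$. It suffices to find $s_*$, with $|s_*|\le\pi/q$, such that $P_{s_*}$ preserves a non-zero isotropic subspace and $1$ is not an eigenvalue of $P_s$ for $s$ between $0$ and $s_*$.

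The set of $s$ for which $P_s$ preserves a non-zero isotropic subspace is closed, by compactness of the Grassmannians. If it contains $0$, we are done. Otherwise let $I$ be the component of its complement that contains $0$.

Complexify $\R^{2n}$, write $\mathrm i$ for the new imaginary unit, and let $\langle\cdot,\cdot\rangle$ be the Hermitian product, linear in the first argument. The Krein form $\kappa(x,y)=\langle-\mathrm iJx,y\rangle$ is Hermitian and invariant under real symplectic maps. It descends to the complexification of $F^\omega/F$. Let $s\in I$ and let $x$ be an eigenvector of $P_s$. Then $\kappa(x,x)\ne0$, since otherwise the real and imaginary parts of $x$ would span an invariant isotropic subspace. It follows that the eigenvalues of $P_s$ have modulus one and are not real, and that $\kappa$ is definite on each eigenspace.

Let $\phi(s)\in(0,\pi)$ be the smallest positive argument of an eigenvalue of $P_s$, and let $\sigma(s)=\pm1$ be the sign of $\kappa$ on the corresponding eigenspace. The function $\phi$ is continuous on $I$. Take $s\in I$ and a sequence $s'\to s$, $s'\ne s$. Unit eigenvectors of $P_{s'}$ for $e^{\mathrm i\phi(s')}$, represented in $W(0)\otimes\C$, subconverge to an eigenvector of $P_s$ for $e^{\mathrm i\phi(s)}$. In particular $\sigma$ is locally constant, hence constant on $I$.

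Let $y(t)$ and $x(t)$ be the solutions for $A_{s'}$ and $A_s$ that start at these eigenvectors and at their limit, respectively. We have $\frac d{dt}\kappa(x,y)=\mathrm i(s-s')\langle\Pi x,y\rangle$. Integration gives
\[
\big(e^{\mathrm i(\phi(s)-\phi(s'))}-1\big)\,\kappa(x(0),y(0))=\mathrm i(s-s')\int_0^q\langle\Pi x,y\rangle\,dt .
\]
Therefore, along the subsequence,
\[
\frac{\phi(s)-\phi(s')}{s-s'}\longrightarrow\frac{\int_0^q|\Pi x|^2\,dt}{\kappa(x(0),x(0))}.
\]
For every $t$ we have $|\kappa(x(0),x(0))|=|\kappa(\Pi x(t),\Pi x(t))|\le|\Pi x(t)|^2$. So all Dini derivatives of $\sigma\phi$ on $I$ are at least $q$. Consequently
\[
\phi(s)\geq\phi(0)+q|s|\qquad\text{for all }s\in I\text{ with }\sigma s\geq0.
\]
Since $\phi<\pi$, the interval $I$ has an endpoint $s_*$ with $\sigma s_*>0$ and $|s_*|\le\pi/q$. For $s$ between $0$ and $s_*$ the spectrum of $P_s$ lies in $\{e^{\mathrm i\phi};\,\phi(0)\le|\phi|\le\pi\}$, and by continuity this includes $s=s_*$. Finally $s_*\notin I$, so $P_{s_*}$ preserves a non-zero isotropic subspace. \qed

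\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

If $a$ has positive homotopy weights, renumber the coordinates so that $\ell_0^a$ is the smallest of them. Otherwise keep any numbering. Write $a=g^q$ with $1\le q<p$, and use the notation of Lemma \ref{lem:matching}. With this choice, $\beta_j$ is the smallest positive number congruent to $\vt_j$ modulo $2\pi$. Hence all loops $\Delta(b')\in\A_q$ with $0<qb_j'<\beta_j$ are non-degenerate and have the same index $\mu_0$.

For very small $b'$, the loop $\Delta(b')$ is the Hessian loop of the $q$-th iterate of the shortest axis of a thin ellipsoid. This orbit has index $k_a$, by \eqref{eq:index}; see also the proof of \cite[Proposition 2.6]{AM}. So Lemma \ref{lem:tube}(3) reads
\begin{equation}\label{eq:shift}
\mu(\ga)=k_a+\mu(A[x])-\mu_0 .
\end{equation}

Take $b$ and $U$ from Lemma \ref{lem:matching} and put $k'=\min\{k,\#U\}$. On the sum of the lines with $j\notin U$, use (L4) to perturb $\Delta(b)$ slightly to a hyperbolic loop. On $k'$ of the lines with $j\in U$, use Lemma \ref{lem:connected}(1) with $n=1$ to replace the constant loop by a larger non-degenerate loop whose index is greater by one. A non-degenerate rotation has odd index, so these new loops have even index and are therefore hyperbolic. We obtain a non-degenerate $B>-\Theta$ with $\mu(B)=\mu_0+k'$ and $e(B)=\#U-k'$. Lemma \ref{lem:connected}(2) then gives a loop $A>-\Theta$ with
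\[
\mu(A)=\mu_0+k,\qquad e(A)\le\#U-k'\le\max\{\wh_a-k_a-k,\,0\}.
\]

It remains to realize $A$. Choose the ellipsoid so that $b_1^0-\theta_1\equiv2\pi/q$ modulo $2\pi$. The solution $x$ of $K_0$ through $(\frac12,0,\dots,0)$ then has minimal period $q$. The segment from $\Delta(b^0)$ to $A$ consists of loops greater than $-\Theta$. Parts (1) and (2) of Lemma \ref{lem:cutoff}, applied to this segment, give a smooth $K$ with $\Hess K>-\Theta$ for which $x$ is a solution with $A[x]=A$. By Lemma \ref{lem:tube} and \eqref{eq:shift}, we get a smooth strictly convex form with a simple closed orbit $\ga$ in the class $a$ such that $\mu(\ga)=k_a+k$ and $e(\ga)\le\max\{\wh_a-\mu(\ga),0\}$. Theorem \ref{thm:main} gives the opposite inequality. \qed

\end{document}
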